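\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\Qp}{\mathbb{Q}_p}\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\len}{\operatorname{length}}\newcommand{\chr}{\operatorname{char}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\mm}{\mathbf{m}}\newcommand{\xx}{\mathbf{x}}\newcommand{\sg}{\mathsf{g}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}
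\newcommand{\ve}{\varepsilon}\newcommand{\one}{\mathbf{1}}\newcommand{\oT}{\overline{T}}

\begin{document}
\title{Anticyclotomic main conjectures over totally real fields at supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve over a totally real field $F$ of degree $d$, let $K/F$ be a CM extension, and let $p\ge5$ be a prime of good reduction that splits completely in $K$. The reduction may be supersingular at some or all of the primes above $p$. Under hypotheses on $E[p]$, we prove the plus and minus main conjectures for $E$ over the anticyclotomic $\Zp^d$-extension of $K$, integrally and for both root numbers, whenever Leopoldt's conjecture holds for $F$ and $p$. This covers every real abelian field $F$. The lower bound for Selmer groups comes from an explicit family of theta series on $\mathrm U(2,2)$ whose singular Fourier coefficients are anticyclotomic $p$-adic $L$-values. No previously known main conjecture is used.
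\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The anticyclotomic main conjecture for an elliptic curve takes one of two forms according to the root number, and its Selmer groups depend on the reduction type at $p$. In this article we prove both forms over a large class of totally real fields, at primes of supersingular as well as ordinary reduction.

Over $\QQ$, Bertolini--Darmon \cite{BD} bounded the Selmer group by the $p$-adic $L$-function at ordinary primes. Darmon--Iovita \cite{DI} and Pollack--Weston \cite{PW} did the same for the plus and minus Selmer groups at split supersingular primes. Burungale--B\"uy\"ukboduk--Lei \cite{BBL} extended this inclusion to abelian varieties of $\GL_2$-type and to inert primes. By the work of Howard \cite{Ho}, the opposite inclusion comes down to showing that a level-raised form with trivial residual Selmer group has a toric period prime to $p$. Following W.~Zhang \cite{Zh}, this has been deduced from the cyclotomic main conjecture over $\QQ$. See \cite{BLV,LZh} for the anticyclotomic results, and \cite{SU,CLW} for the cyclotomic conjecture.

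Over a totally real field, the upper bound at ordinary primes is due to Longo \cite{Lo}, Van Order \cite{VO} and Wang \cite{Wg}, and the Eisenstein congruences of Wan \cite{Wan} give lower bounds for ordinary forms. Tamiozzo \cite{Ta} bounded Selmer groups over $K$ and isolated the above statement on toric periods as the missing step towards equality. To our knowledge, the main conjecture has not been proved for non-CM curves at supersingular primes when $F\ne\QQ$.

Let $F$ be totally real of degree $d$, let $K/F$ be a CM extension, and let $p\ge5$ split completely in $K$. Let $E/F$ be a modular elliptic curve whose conductor $\fn$ is prime to $p$ and to the discriminant of $K/F$. Write $\fn=\fn^+\fn^-$, where the primes of $\fn^+$ split in $K$ and those of $\fn^-$ are inert, and assume that $\fn^-$ is square-free. We are in the \emph{definite} case, where the root number is $+1$, if the number of primes of $\fn^-$ has the parity of $d$. Otherwise we are in the \emph{indefinite} case. Consider the following hypotheses.
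\begin{itemize}
\item[(\textbf{Im})] The map $G_F\to\mathrm{Aut}(E[p])$ is surjective.
\item[(\textbf{ram})] $E[p]$ is ramified at each prime of multiplicative reduction, and $H^2(F_u,\mathrm{ad}^0E[p])=0$ at each prime $u$ of additive reduction.
\item[(\textbf{na})] $a_v(E)\not\equiv1\bmod p$ for every $v\mid p$.
\item[(\textbf{Leo})] Leopoldt's conjecture holds for $F$ and $p$.
\end{itemize}
For a curve without complex multiplication, (\textbf{Im}) and (\textbf{ram}) exclude finitely many $p$. Hypothesis (\textbf{na}) is automatic at supersingular $v$. Hypothesis (\textbf{Leo}) does not involve $E$ or $K$, and it holds for all $p$ if $F/\QQ$ is abelian \cite{Br}.

Let $K_\infty/K$ be the anticyclotomic $\Zp^d$-extension, $\Gamma$ its Galois group and $\Lambda=\Zp[[\Gamma]]$. Choose a sign at each supersingular $v\mid p$, and write $\bullet$ for this collection of signs. It determines a compact Selmer group $H^1_\bullet$ and the Pontryagin dual $X_\bullet$ of a discrete Selmer group over $K_\infty$. In the definite case it also determines a $p$-adic $L$-function $L_p(E,K)^\bullet=\cL^\bullet(\cL^\bullet)^\iota$, where $\iota$ is inversion on $\Gamma$. In the indefinite case it determines a Heegner class $z^\bullet\in H^1_\bullet$. Our main result is the following.

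\begin{theorem}\label{main}
Assume \textup{(\textbf{Im})}, \textup{(\textbf{ram})} and \textup{(\textbf{na})}, and let $\bullet$ be any choice of signs.
\begin{itemize}
\item[i)] In the definite case, $\cL^\bullet\neq0$, the module $X_\bullet$ is torsion, and $(L_p(E,K)^\bullet)\subset\chr(X_\bullet)$.
\item[ii)] In the indefinite case, $z^\bullet\ne0$, the modules $H^1_\bullet$ and $X_\bullet$ have rank one, and
\[\chr(H^1_\bullet/\Lambda z^\bullet)^2\subset\chr(X_{\bullet,\mathrm{tors}}).\]
\end{itemize}
If \textup{(\textbf{Leo})} holds, for instance if $F/\QQ$ is abelian, then both inclusions are equalities of ideals of $\Lambda$.
\end{theorem}

The inclusions adapt known arguments, and the main point is the equality. For the next statement, let $\theta_K\in\Zp$ be the toric period of the $p$-indivisible quaternionic form attached to $E$ in the definite case. In the indefinite case, let $y_K\in E(K)\otimes\Zp$ be the Heegner point for a parametrization that is surjective on $p$-adic Tate modules.

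\begin{corollary}\label{cor}
Assume all four hypotheses. Put $r=0$ in the definite case and $r=1$ in the indefinite case. Then $\Sel_{p^\infty}(E/K)$ has corank $r$ if and only if $\ord_{s=1}L(E/K,s)=r$. When this holds,
\[\#\mathrm{Sha}(E/K)[p^\infty]=\begin{cases}[\Zp:\Zp\theta_K]^2&\text{if }r=0,\\ [E(K)\otimes\Zp:\Zp y_K]^2&\text{if }r=1.\end{cases}\]
\end{corollary}

\begin{remark}
Corollary \ref{cor} is the $p$-part of the Birch and Swinnerton-Dyer formula with automorphic periods. We do not compare these with N\'eron periods, and we do not treat primes above $p$ that are inert in $K$. In \S\ref{sec:gal} we use Mok's endoscopic classification \cite{Mok} for the quasi-split group $\mathrm U(2,2)$, and hence the stabilization of the twisted trace formula on which it rests.
\end{remark}

We now outline the proof. The signed $p$-adic $L$-functions and Selmer groups are introduced in \S\ref{sec:L} and \S\ref{sec:sel}. In \S\ref{sec:theta} we lift a quaternionic form $g$ of finite slope, twisted by a $p$-adic anticyclotomic character $\chi$, from a definite group $\mathrm U(2)$ to an overconvergent form on $\mathrm U(2,2)$. One non-singular Fourier coefficient of the lift is a value of the $p$-stabilized form, so the lift is non-zero. Its singular coefficients are multiples of the $p$-adic $L$-function at $\chi$. A zero of that function therefore gives a point of the cuspidal eigenvariety with Galois representation $(V_g\otimes\chi)\oplus\Qp\oplus\Qp(1)$.

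In \S\ref{sec:gal} we extract a Selmer class from this point. This is where (\textbf{Leo}) enters: it excludes an extension of $\Qp$ by $\Qp(1)$ coming from a global unit. The result says nothing about multiplicities of zeros. In \S\ref{sec:prim} we show that it nevertheless implies the statement on toric periods, by comparing the two refinements at a supersingular prime. The Euler system of \S\ref{sec:ES} then gives an exact formula at each character of $\Gamma$, from which Theorem \ref{main} follows in \S\ref{sec:proof}.

Deforming a non-tempered form on an eigenvariety is the method of Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SUicm}; see also Hernandez \cite{He}. The idea that a toric period governs the boundary of a theta lift from a definite $\mathrm U(2)$ appears in the Selmer converse over $\QQ$ announced by OpenAI \cite{OA} and explained by Burungale--Tian \cite{BT}. That work uses signature $(3,1)$, tame deformations and Greenberg Selmer groups.

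\section{Set-up and notation}

We assume (\textbf{Im}), (\textbf{ram}) and (\textbf{na}) throughout, and fix $\overline{\QQ}_p\simeq\mathbb C$. The letter $v$ denotes a prime of $F$ above $p$, and $w,\bar w$ are the primes of $K$ above it. Reciprocity maps send uniformizers to geometric Frobenius elements. The cyclotomic character $\ve$ is then $z|z|$ on $\Qp^\times$, and it has Hodge--Tate weight one. Let $\eta_K$ be the character of $K/F$, and let $\tau\in G_F\setminus G_K$.

Put $T=T_pE$, $T_n=T/p^n$, $\oT=T_1$, $\Ad=\mathrm{ad}^0\oT$ and $a_u=a_u(E)$. By (\textbf{Im}) and a lemma of Serre, both $G_F$ and $G_K$ have image $\GL_2(\Zp)$. By (\textbf{ram}), the conductor of $\oT$ is $\fn$. At supersingular $v$ we have $a_v=0$.

The inertia groups $I_v\simeq\Zp$ generate an open subgroup of $\Gamma$. Primes that are not split in $K/F$ split completely in $K_\infty/K$. Fix $v_0\mid p$, let $\Gamma_0\simeq\Zp$ be the quotient of $\Gamma$ unramified outside $v_0$, and put $\Lambda_0=\Zp[[\Gamma_0]]$. Characters $\chi$ of $\Gamma$ take values in a finite extension $L/\Qp$, enlarged when necessary, with integers $\mathcal O$ and uniformizer $\varpi$. We write $z(\chi)$ for the specialization of $z$ at $\chi$.

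\subsection{Admissible primes}
A prime $q\nmid p\fn$ of $F$ is \emph{$n$-admissible} if it is inert in $K$, $\Nm q^2\not\equiv1\bmod p$, and $a_q\equiv\pm(\Nm q+1)\bmod p^n$. Then $T_n\simeq\ZZ/p^n\oplus\mu_{p^n}$ over $K_q$. Accordingly $H^1(K_q,T_n)=H^1_{\rm ur}\oplus H^1_{\rm ord}$ is a hyperbolic plane over $\ZZ/p^n$ for the symmetric Tate pairing. We write $v_q$ and $\partial_q$ for the two projections.

\begin{lemma}\label{cheb}
Let $s\in H^1(K,\oT)$ and $\psi\in H^1(F,\Ad(1))$ be non-zero, and let $l$ be a linear form on a finite-dimensional subspace $Y\subset H^1(F,\Ad)$. There are infinitely many $n$-admissible $q$ at which $s$ and $\psi$ are non-zero and the restriction $Y\to H^1_{\rm ur}(F_q,\Ad)\simeq\mathbb F_p$ is $l$. Any of these conditions may be omitted.
\end{lemma}
\begin{proof}
The group $\mathrm{Gal}(K(T_n)/F)=\GL_2(\ZZ/p^n)\times\{\pm1\}$ has trivial $H^1$ with coefficients in $\oT$, $\oT\otimes\eta_K$ and $\Ad(1)$, because scalars act non-trivially. The same holds for $\Ad$ by \cite[Lemma 1.2]{Fl}. These modules are absolutely irreducible and pairwise non-isomorphic. Hence a non-zero $\tau$-eigencomponent of $s$, the class $\psi$ and a basis of $Y$ cut out linearly disjoint extensions of $K(T_n)$, whose groups are the respective modules.

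Take $\sigma$ non-trivial on $K$ and acting on $T_n$ as $\pm\mathrm{diag}(2,1)$, with the sign of the chosen eigencomponent. The $\sigma$-coinvariants of each module involved are one-dimensional, and suitable lifts of $\sigma$ give our cocycles arbitrary values in them. Apply Chebotarev's theorem.
\end{proof}

\subsection{Quaternionic forms}
A finite set $Q$ of $n$-admissible primes is \emph{definite} if $\#Q+\#\{u\mid\fn^-\}\equiv d\bmod2$, and \emph{indefinite} otherwise. Let $B\supset K$ be the quaternion algebra of discriminant $\fn^-Q$ that is totally definite in the first case and split at one real place in the second. Let $\mathscr O\supset\mathcal O_K$ be an Eichler order of level $\fn^+$. In the first case put $X_Q=B^\times\backslash\widehat B^\times/\widehat F^\times\widehat{\mathscr O}^\times$. In the second, let $X_Q$ be the Shimura curve of level $\widehat F^\times\widehat{\mathscr O}^\times$, and $J_Q$ its Jacobian. All stabilizers have order prime to $p$, since $p\ge5$ is unramified in $F$.

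\begin{defn}
A \emph{form of level $Q$} modulo $p^n$ is a surjection $h:\Zp[X_Q]\to\ZZ/p^n$, respectively a $G_F$-equivariant surjection $h:T_pJ_Q\to T_n$, such that $h\circ T_u=a_uh$ for all $u\nmid\fn Q$. For definite $Q$, a \emph{lift of level $Q$} is a Hecke eigenform $g:X_Q\to\Zp$ that reduces to a form modulo $p$. We write $T_g\subset V_g$ for its Galois representation, of determinant $\ve$.
\end{defn}

The curve $E$ gives compatible forms $f$ of level $\emptyset$ for all $n$.

In the Bruhat--Tits tree at $v$, the vertex $\mathscr O_v$ lies on the apartment of $K_v^\times$. Fix a ray leaving the apartment there. For $\mm=(m_v)$ with $m_v\ge-1$, let $b_\mm\in B_p^\times$ move $m_v+1$ steps along each ray. For $t\in\widehat K^\times$, let $x_\mm(t)\in X_Q$ be the CM point defined by $tb_\mm$. Its conductor is $\prod v^{m_v+1}$.

\section{$p$-adic $L$-functions}\label{sec:L}

\subsection{Three-term relations}
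Fix $v$ and a generator $\gamma$ of $I_v$. Put
\[\omega_m=\gamma^{p^m}-1,\qquad\Phi_m=\omega_m/\omega_{m-1},\qquad\widetilde\omega_m=\prod_{1\le j<m,\ j\not\equiv m\ (2)}\Phi_j,\qquad\omega'_m=\omega_m/\widetilde\omega_m.\]
Let $\Lambda'$ be $\Lambda$, or $\Lambda_0$ if $v=v_0$. We consider sequences $c_m\in\Lambda'/\omega_m$, for $m\geq 0$, such that
\begin{equation}\label{rec}
\mathrm{pr}(c_{m+1})=a\,c_m-\xi(c_{m-1})\qquad(m\ge1).
\end{equation}
Here $a\in\Zp$, $\mathrm{pr}$ is the projection, and $\xi:\Lambda'/\omega_{m-1}\to\Lambda'/\omega_m$ is multiplication by $\Phi_m$. Let $\lambda$ be a root of $X^2-aX+p$ with $\ord_p\lambda<1$. The elements $\lambda^{-m-1}(c_m-\lambda^{-1}\xi c_{m-1})$ are compatible. They define an analytic function $c_\lambda$ on the space of characters, which lies in $\Lambda'$ if $\lambda$ is a unit. We call $c$ \emph{primitive} if $c_0$ and $c_1$ are units.

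\begin{lemma}\label{seq}
Suppose $p\mid a$, and let $\lambda,\lambda'$ be the two roots. The sequences \eqref{rec} form a free $\Lambda'$-module $\mathscr S_a$ of rank two, and a primitive $c$ belongs to a basis $c,c'$. If $\chi$ has infinite order on $I_v$, then $c_\lambda c'_{\lambda'}-c_{\lambda'}c'_\lambda$ is non-zero at $\chi$. If $\chi$ has finite order on $I_v$, then $c_\lambda(\chi)\ne0$.
\end{lemma}
\begin{proof}
By Sprung's factorization (\cite{Sp}, \cite[\S3.2]{BBL}), the sequences are given by
\[\begin{pmatrix}c_m\\-\xi c_{m-1}\end{pmatrix}=C_m\cdots C_1\begin{pmatrix}c^\sharp\\c^\flat\end{pmatrix},\qquad C_j=\begin{pmatrix}a&1\\-\Phi_j&0\end{pmatrix},\]
for unique $c^\sharp,c^\flat\in\Lambda'$. This applies because $\Lambda'$ is topologically free over $\Zp[[I_v]]$. Primitivity means that $c^\sharp$ and $c^\flat$ are units. The determinant in the statement is $\prod_j\Phi_j/p$, up to a unit and a non-zero constant.

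Let $\chi$ have order $p^m>1$ on $I_v$. Then $c_\lambda(\chi)=\lambda^{-m-1}c_m(\chi)$. Modulo $p$, the element $c_m$ is a unit times $\widetilde\omega_m$, and $\ord_p\widetilde\omega_m(\chi)<1$. Hence $c_\lambda(\chi)\neq0$. If $\chi$ is trivial on $I_v$, then $\lambda^2c_\lambda(\chi)=c_1(\chi)-\lambda'c_0(\chi)$ is a unit.
\end{proof}

For $m_v\ge0$, let $\Lambda_\mm$ be the quotient of $\Lambda$ by the elements $\omega_{m_v}$, one for each $v$. Let $\mathsf H$ be one of the functors $M\mapsto M$ and $M\mapsto H^1(K,T_n\otimes M)$ on finite $\Lambda/p^n$-modules. Both are left exact, since $\oT$ has no $G_K$-invariants. Suppose that elements $c_\mm\in\mathsf H(\Lambda_\mm/p^n)$ satisfy \eqref{rec} in each variable, with $a=a_v$.

At ordinary $v$, stabilize with the unit root. At supersingular $v$, keep only those $m=m_v$ for which $(-1)^m$ is the chosen sign. The identity $\Phi_mc_m=-\xi\xi c_{m-2}$ shows by induction that $\omega'_m$ kills $c_m$. By left exactness, $c_m$ is $(-1)^{\lfloor m/2\rfloor}\widetilde\omega_m$ times a unique element with coefficients modulo $\omega_m'$. These elements are compatible by \eqref{rec}. Doing this at all $v$ and passing to the limit gives the \emph{signed element} $c^\bullet\in\mathsf H(\Lambda/p^n)$.

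\subsection{Theta elements}
Let $h$ be a form or a lift of definite level. Put $\theta_\mm(h)=\sum_th(x_\mm(t))[t]$, the sum being over the ring class group modulo $\widehat F^\times$ and $[t]$ the image of $t$ in the corresponding quotient of $\Gamma$. Let $\theta_K(h)$ be the sum of $h$ over the points $x_\mm(t)$ of conductor one. The Hecke relations give \eqref{rec} in each variable. They also give, up to an index of units that is prime to $p$,
\begin{equation}\label{bottom}
\theta_0=(a-\sigma_w-\sigma_{\bar w})\theta_{-1},\qquad\mathrm{pr}(\theta_1)=a\theta_0-(p-1)\theta_{-1},
\end{equation}
where $a=a_v(h)$ and $\sigma_w$ is Frobenius. For a form $h$, let $\cL^\bullet(h)$ be the signed element, and put $\cL^\bullet=\cL^\bullet(f)\in\Lambda$. By \eqref{bottom} and (\textbf{na}),
\begin{equation}\label{triv}
\cL^\bullet(h)(1)=(\text{unit})\cdot\theta_K(h).
\end{equation}
We write $\theta_m(h)$ for the projection to $\Gamma_0$ of $\theta_\mm(h)$, where $m_{v_0}=m$ and $m_v=-1$ for $v\neq v_0$.

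\begin{proposition}\label{mu}
For all large $m$, we have $\theta_m(h)\not\equiv0\bmod p$. The same holds for the unit root stabilization if $v_0$ is ordinary. Moreover $\cL^\bullet(h)\not\equiv0\bmod p$.
\end{proposition}
\begin{proof}
We follow Vatsal's method and work modulo $p$. Let $\mathcal G=\widehat K^\times/K^\times\widehat F^\times\prod_{u\ne v_0}\mathcal O_{K,u}^\times$, and let $\Delta$ be its torsion subgroup, so that $\Gamma_0=\mathcal G/\Delta$. For large $m$, the coefficient of $t$ in $\theta_m(h)$ is $\sum_{\delta\in\Delta}h(x_m(\delta t))$.

Since $K\cap F_{v_0}=F$, the ideles that are trivial at $v_0$ map onto a copy of the group of prime-to-$v_0$ ideals of $K$ modulo those of $F$. Its torsion subgroup $\Delta_1$ has as an $\mathbb F_2$-basis the uniformizers $\varpi_u$ at the primes ramified in $K/F$. Summing over $\Delta_1$ thus replaces $h$ by $h_1=\prod_u(1+\varpi_u)h$, where $\varpi_u$ acts by right translation.

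By strong approximation, a function on $B^\times\backslash\widehat B^\times$ that is invariant under two distinct conjugates of $\GL_2(\mathcal O_{F,u})$ factors through the reduced norm. No non-zero function with the Hecke eigenvalues of $\oT$ does so. Hence $h_1\ne0$, and the same holds for its stabilization. Since $\oT\not\simeq\oT\otimes\eta_K$, neither of the functions $(1\pm\eta_K\circ\mathrm{Nrd})h_1$ factors through the norm. So $h_1$ is non-constant on some fibre of the norm that meets the orbit of $x_m$.

Let $\delta$ run through representatives of $\Delta/\Delta_1$. No two of them differ by an idele trivial at $v_0$. For such elements and large $m$, the theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV} says that the tuples $(x_m(\delta t))_\delta$, for $t\in\mathcal G$, fill every product of fibres of the norm that they meet. Varying a single entry shows that the coefficient of $t$ is not constant.

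Finally, by \eqref{bottom}, the image of $\cL^\bullet(h)$ in $\Lambda_0/p$ is a unit times the signed element of the sequence $\theta_m(h)$.
\end{proof}

\section{Coleman maps and Selmer groups}\label{sec:sel}

\subsection{Local conditions at $p$}
Let $T'\subset V'$ be attached to $E$ or to a lift, and let $a$ be its Hecke eigenvalue at $v$. Let $\lambda$ be a root of $X^2-aX+p$ with $\ord_p\lambda<1$. Write $\cR(\delta)$ for the rank one $(\varphi,\Gamma)$-module over the Robba ring attached to a character $\delta$ of $\Qp^\times$. Recall that there is no non-zero map $\cR(\delta)\to\cR(\delta')$ unless $\delta/\delta'=z^i$ with $i\ge0$. At $w$ there is an exact sequence
\[0\to\cR(\delta^+)\to D(V'\otimes\chi)\to\cR(\delta^-)\to0,\qquad\delta^+=\ve\chi_w\mathrm{unr}(\lambda),\quad\delta^-=\chi_w\mathrm{unr}(\lambda^{-1}),\]
where $\mathrm{unr}(\lambda)$ is unramified and sends $p$ to $\lambda$. The number $\chi_w(p)$ is a principal unit. The root $\lambda$ has valuation $1/2$ or is a unit not congruent to $1$, and $\lambda^2\notin\{1,p\}$. Comparing values at $p$ gives:
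\begin{equation}\label{nomaps}
\begin{gathered}
\cR(\delta^+)\text{ has no non-zero map to }\cR(\ve),\ \cR(\ve\chi_w^2),\ \cR(\delta^-)\text{ or }\cR(\ve\delta^-);\\
\cR\text{ and }\cR(\ve)\text{ have no non-zero map to }\cR(\delta^-).
\end{gathered}
\end{equation}
Let $H^1_\lambda\subset H^1(K_w,V'\otimes\chi)$ be the kernel of the map to $H^1(\cR(\delta^-))$. It is a line, orthogonal to the corresponding line for $\chi^{-1}$. It equals $H^1_f$ if $\chi$ is unramified at $w$.

By (\textbf{na}), $H^1(K_w,T'\otimes\Lambda)$ is free of rank two and its formation commutes with base change.

\begin{proposition}\label{col}
If $v$ is supersingular, there is a $\Lambda$-linear map $c:H^1(K_w,T'\otimes\Lambda)\to\mathscr S_a$ with the following properties.
\begin{itemize}
\item[i)] If $\chi$ has order $p^j$ on $I_v$, then $c_j(z)(\chi)=0$ if and only if $z(\chi)\in H^1_f$. In that case $c_m(z)(\chi)=0$ for all $m\ge j$.
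\item[ii)] The sequence $c(z)$ is primitive if the image of $z$ in $H^1(K_w,\oT)$ is not in $H^1_f$.
\item[iii)] If $z(\chi)\in H^1_\lambda$, then $c_\lambda(z)(\chi)=0$.
\end{itemize}
\end{proposition}
\begin{proof}
This is the theory of Coleman maps of Kobayashi \cite{Ko} and Sprung \cite{Sp}, in two variables. The character $G_{K_w}\to\Gamma$ factors through the $\Zp^2$-extension of $\Qp$, whose inertia group maps isomorphically onto $I_v$. Over that extension, the two $\varphi$-eigencomponents of the regulator of Loeffler--Zerbes \cite{LZ} factor through Sprung's matrix by integral maps $\mathrm{Col}^\sharp$ and $\mathrm{Col}^\flat$; see \cite[\S2.3]{BL} and \cite[\S5]{BBL}. Here we trivialize the Yager module to obtain coefficients in $\Zp$.

Extend scalars to $\Lambda$, and let $c(z)$ be the sequence with these two coordinates. Then $c_\lambda$ is, up to a constant, the regulator of the quotient $\cR(\delta^-)$, which gives iii). Part i) is the interpolation of the dual exponential. At the trivial character both Coleman maps are surjective with kernel $H^1_f$ \cite[\S\S4.1--4.2]{BBL}, which gives ii).
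\end{proof}

Define $H^1_\bullet(K_w,T\otimes\Lambda)$ to be the kernel of $z\mapsto c(z)^\bullet$ if $v$ is supersingular, and the cohomology of the ordinary line if $v$ is ordinary. It is a direct summand of rank one lifting $H^1_f(K_w,\oT)$. It specializes to $H^1_f$ at the trivial character and at a Zariski dense set of characters of finite order. Hence these conditions are self-dual and are exchanged by $\tau$.

\subsection{Selmer groups}
For a $\Lambda$-algebra $A$, define $\Sel_Q(T\otimes A)$ by the following local conditions: $H^1_\bullet$ at $p$, $H^1_{\rm ord}$ at $Q$, and unramified elsewhere. If $Q\ne\emptyset$, we require $p^nA=0$. The residual group $\Sel_Q(\oT)$ does not depend on $\bullet$.

By (\textbf{ram}), inertia invariants commute with base change. So these conditions define a Selmer complex \cite{NeS} that is perfect, compatible with base change, and self-dual by means of $\tau$. At $q\in Q$ the local complex is $H^0\oplus H^1_{\rm ord}[-1]$. Since $H^0(K,\oT)=0$, the Selmer complex is represented by a square matrix in degrees one and two, and $\Sel_Q(T\otimes A)$ is the kernel of this matrix over $A$. In particular,
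\begin{equation}\label{cart}
\Sel_Q(T_n\otimes\chi)[\varpi]=\Sel_Q(\oT)\otimes\mathcal O/\varpi.
\end{equation}
For $Q=\emptyset$ we denote the matrix over $\Lambda$ by $\mathsf M$. We put $H^1_\bullet=\ker\mathsf M$. By duality, $X_\bullet=\operatorname{coker}\mathsf M$ is the Pontryagin dual of the signed Selmer group of $E[p^\infty]$ over $K_\infty$.

\section{Theta series on $\mathrm U(2,2)$}\label{sec:theta}

Fix a lift $g$, a character $\chi$ of $\Gamma$, and at each $v$ a root $\lambda_v$ of $X^2-a_v(g)X+p$ of valuation less than one. Let $\pi$ be the space spanned by the translates of $g$ outside $p$.

\subsection{Distributions on $\mathrm U(2)$}
Regard $B$ as a Hermitian plane over $K$ by left multiplication. Its unitary group is
\[H=\{(t,b)\in K^\times\times B^\times:\Nm t=\mathrm{Nrd}\,b\}/F^\times,\]
acting by $x\mapsto txb^{-1}$. Put $\chi_H(t,b)=\chi(t)$, and view elements of $\pi$ as functions on $H$. A choice of $w\mid v$ identifies $H(F_v)$ with $\GL_2(\Qp)$ and $\chi_H$ with $\chi_w\circ\det$.

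Let $\kappa=(\kappa_v,\kappa'_v)_v$ be characters of $\Zp^\times$. Let $\cA_\kappa$ be the space of functions $\Xi$ on $H(F)\backslash H(\widehat F)$ that are smooth outside $p$, locally analytic at $p$, and satisfy $\Xi(hb)=\kappa_v(b_{11})^{-1}\kappa'_v(b_{22})\Xi(h)$ for lower triangular $b\in\GL_2(\Zp)$. With $h_s=\left(\begin{smallmatrix}p&0\\s&1\end{smallmatrix}\right)$, put
\[U'_v\Xi(h)=\sum_{s\bmod p}\Xi(hh_s^{-1}),\qquad U''_v\Xi(h)=\sum_{s\bmod p}\Xi(phh_s^{-1}).\]
For a fixed tame level and radius of analyticity, these are the usual Banach spaces of overconvergent forms. They vary in families, and $\prod_vU'_v$ is compact \cite{Ch}.

For $\kappa=1$ the variable at $v$ is a pair $(M,z)$. Here $M=h\Zp^2$ is a lattice, and $z$ is the line spanned by the second column of $h$, viewed as an end of the tree. For $\phi\in\pi$, let $\phi_\lambda$ be the function of oriented edges obtained by forming $\phi(\text{target})-\lambda_v^{-1}\phi(\text{source})$ at each $v$. Its sum over the $p$ edges that continue an edge $e$ is $\lambda_v\phi_\lambda(e)$.

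Integration against $\phi_\lambda$ is therefore an eigenfunctional for $U'_v$ and $U''_v$, with eigenvalue $\lambda_v$, on the Iwahori invariant functions. Since $\ord_p\lambda_v<1$, the control theorem extends it uniquely to an eigenfunctional $\mu_\phi$ on $\cA_1$. For fixed $M$, and for the $i$-th edge $e$ of a path starting at $M$,
\begin{equation}\label{mass}
\text{the set of ends beyond $e$ has mass }\lambda_v^{1-i}\phi_\lambda(e).
\end{equation}
Put $\mu_{\phi,\chi}(\Xi)=\mu_\phi(\chi_H\Xi)$. This is a functional on $\cA_\kappa$ for $\kappa_v=\chi_w$ and $\kappa'_v=\chi_w^{-1}$. Its eigenvalues are $\lambda_v\chi_w(p)$ for $U'_v$ and $\lambda_v\chi_w(p)^{-1}$ for $U''_v$.

Let $H_0=\{(t,t)\}\simeq K^\times/F^\times$, and let $(M_0,z_0)$ be the origin and the end of our fixed rays. The orbit map of $H_0$ through this point is a local isomorphism. Pull back $\mu_\phi$ along it, and let $\cL_\lambda(\phi,\chi)$ be the integral of $\chi$ over $H_0(F)\backslash H_0(\widehat F)$.

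\begin{lemma}\label{test}
Let $\chi$ be a character of $\Gamma_0$ at which the $\lambda_{v_0}$-stabilization of $(\theta_m(g))_m$ vanishes. Then $\cL_\lambda(\phi,\chi)=0$ for all $\phi\in\pi$.
\end{lemma}
\begin{proof}
The character $\chi$ is locally constant in the variables $v\ne v_0$, and the integral in the remaining variable is a limit of Riemann sums. By \eqref{mass} and \eqref{bottom}, $\cL_\lambda(g,\chi)$ is thus a multiple of the given value.

The functional $\cL_\lambda(\cdot,\chi)$ is equivariant under $K_u^\times$ for every $u\nmid p$. The local equivariant functional is unique up to a scalar and is non-zero on the $\mathscr O_u^\times$-fixed line \cite{GP,CST}. At split $u$ it is the normalized zeta integral, so this holds for every unramified $\chi_u$. Hence a functional that vanishes on $g$ is zero.
\end{proof}

\subsection{Overconvergent forms}
Let $G$ be the quasi-split unitary group in four variables for $K/F$, with Siegel Levi subgroup $\GL_{2/K}$. We identify $G(F_v)$ with $\GL_4(\Qp)$ through $w$, so that $m\in\GL_2(K_v)$ becomes $\mathrm{diag}(m_w,{}^tm_{\bar w}^{-1})$.

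We use overconvergent locally analytic forms of Iwahori level and arbitrary tame level \cite{AIP,Bra,BP}. They live on the Shimura variety of the similitude group, of which we keep only the components uniformized by $G$. Their weights are the characters of the diagonal torus over $\Zp$. For diagonal $t$ contracting the upper unipotent subgroup, $U_t$ denotes the Hecke operator, normalized as an average. The compact operator $U$ corresponds to $t=(p^2,p,1,p^{-1})$ at every $v$. We need the following standard facts.
\begin{itemize}
\item[(O1)] A form is determined by its Fourier coefficients $A(\beta,\sg,m)$ at the ordinary cusps. Here $\beta$ is a Hermitian $2\times2$ matrix, $\sg\in G(\widehat F^{p})$ and $m\in\GL_2(K_p)$. The form is cuspidal if $A$ vanishes for all singular $\beta$. With $N_0$ the integral upper unipotent subgroup of the Levi, $U_t$ replaces $A$ by
\[\one[{}^tm\beta\bar m\text{ integral}]\cdot\frac1{[N_0:tN_0t^{-1}]}\sum_{n\in N_0/tN_0t^{-1}}A(\beta,\sg,mnt).\]
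A holomorphic form of Iwahori level is overconvergent. Its coefficient $A(\beta,\sg,m)$ is the classical coefficient at $\sg m$, paired with the translate by $m$ of the highest weight vector. See \cite{Lan,BR}.
\item[(O2)] Let $Y$ be an affinoid mapping to weight space, and fix a tame level and suitable radii. \v Cech cochains give a map $\partial:C^0\to C^1$ of projective Banach $\mathcal O(Y)$-modules, a compact endomorphism $\widetilde U$ of $C^0$, and linear forms $A(\beta,\sg,m)$ on $C^0$. For each $y\in Y$, the kernel of $\partial_y$ is the space of forms of the weight of $y$. On it, $\widetilde U$ and $A$ induce $U$ and the Fourier coefficients. See \cite[\S\S2 and 6]{BP}.
\item[(O3)] Families of cusp forms form projective Banach modules over the full weight space, and eigenforms of small slope and classical weight are classical \cite{Bra}. So every component of the resulting eigenvariety has dimension $4d$ and contains a Zariski dense set of classical points of very regular weight.
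\end{itemize}

\subsection{The theta series}
Let $G\times H$ act on Schwartz functions on $\widehat B^2$ by the Weil representation with trivial splitting characters. For $\xx\in B_v^2$, let $x,y\in M_2(\Qp)$ be the matrices whose columns are the $w$- and $\bar w$-components of its two entries. The Gram matrix of $\xx$ is ${}^txy$, and $h^{-1}\xx m$ corresponds to $(h^{-1}xm_w,{}^thym_{\bar w})$. Extending characters of $\Zp^\times$ by zero, put
\[\Psi_\kappa(\xx)=\prod_v\kappa_v(x_{11})\,\kappa'_v(y_{22})\,\one[x,y\in M_2(\Zp)].\]
For a Schwartz function $\Psi^p$ outside $p$, define $\vartheta(\beta,\sg,m)\in\cA_\kappa$ by the finite sum
\[\vartheta(\beta,\sg,m)(h)=\ve(\Nm\det m)\sum_{\xx\in B^2,\ \mathrm{Gram}(\xx)=\beta}(\sg\Psi^p)(h^{-1}\xx)\,\Psi_\kappa(h^{-1}\xx m).\]
Our theta series is the formal expansion $\Theta=\mu_{\phi,\chi}(\vartheta)$.

\begin{lemma}\label{Up}
The operators $U_t$ for $t=(p,1,1,1)$, $(p,p,1,1)$, $(1,1,1,p^{-1})$ and $(1,1,p^{-1},p^{-1})$ act on $\vartheta$ as $p^{-1}U'_v$, $U'_v$, $p^{-1}U''_v$ and $U''_v$ respectively.
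\end{lemma}
\begin{proof}
Solving successively for $y_{11}$, $y_{12}$ and $x_{22}$ in terms of ${}^txy$, we find that the factor of $\Psi_\kappa$ at $v$ is
\[\one[{}^txy\in M_2(\Zp)]\cdot\one[x_{21}/x_{11}\in\Zp]\cdot\big(\kappa_v(x_{11})\one[x_{12}\in\Zp]\big)\cdot\big(\kappa'_v(y_{22})\one[y_{21}\in\Zp]\big).\]
Let $\Psi'$ be obtained by replacing $(x_{11},x_{12})$ with $(px_{11},px_{12})$ in the third factor.

The operator $U'_v$ gives $\sum_s\Psi_\kappa(h_sx,{}^th_s^{-1}y)$. This equals $\Psi'$, because
\[\sum_s\one[(x_{21}+sx_{11})/px_{11}\in\Zp]=\one[x_{21}/x_{11}\in\Zp].\]
The second $t$ gives $\one[{}^txy\in M_2(\Zp)]\Psi_\kappa(px,y)=\Psi'$. The first $t$ gives $p^{-1}\Psi'$, because $\sum_s\one[x_{12}+sx_{11}\in\Zp]=\one[px_{12}\in\Zp]$ when $px_{11}$ is a unit. The other two cases are symmetric.
\end{proof}

Thus $\Theta$ is an eigenvector. We encode its weight and $U_t$-eigenvalues at $v$ in a character $\eta$ of the diagonal torus of $\GL_4(\Qp)$. By the lemma,
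\begin{equation}\label{eta}
\eta=\big(\delta^+|z|,\ z,\ z^{-1},\ \delta^-z^{-1}|z|^{-2}\big).
\end{equation}

\begin{proposition}\label{coef}
For suitable $\phi$ and $\Psi^p$, the expansion $\Theta$ is non-zero. If $\cL_\lambda(\cdot,\chi)=0$ on $\pi$, then $\Theta(\beta,\sg,m)=0$ for every singular $\beta$ and all $\phi$, $\Psi^p$, $\sg$ and $m$.
\end{proposition}
\begin{proof}
Let $\xx_0$ be a $K$-basis of $B$ and $\beta$ its Gram matrix. Choose $m$ so that $\xx_0m$ corresponds to $x=y=1$. Choose $\Psi^p$ so that $h\mapsto\Psi^p(h^{-1}\xx_0)$ is the characteristic function of a small open subgroup. Since $(h^{-1})_{11}=h_{22}/\det h$, the function $\chi_H(h)\Psi_\kappa(h^{-1}\xx_0m)$ is, at each $v$, the characteristic function of $\{h\in\GL_2(\Zp):h_{22}\in\Zp^\times\}$. This set consists of $p$ of the $p+1$ edges leaving a vertex. So $\Theta(\beta,1,m)$ is a non-zero multiple of the value of $\phi_\lambda$ at a fixed tuple of edges. As $g_\lambda\ne0$ and $B^\times$ is dense in $B_p^\times$, this value is non-zero for some translate $\phi$ of $g$.

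For $\beta=0$ we have $\vartheta=0$. Let $\beta$ have rank one. The relevant $\xx$ are $(c_1x_0,c_2x_0)$, with $c_1,c_2\in K$ fixed and $x_0\in B$ of a given non-zero norm. If there are any, they form one $H(F)$-orbit. After conjugating by $B^\times$, we may assume that the stabilizer is $H_0$. At $v$, the function $h\mapsto\Psi_\kappa(h^{-1}\xx m)$ is either zero or of the form
\[\kappa_v\big((h^{-1}x^\circ)_1\big)\,\kappa_v'\big(({}^thy^\circ)_2\big)\,\one[h^{-1}x^\circ,\ {}^thy^\circ\in\Zp^2],\]
where $x^\circ$ and $y^\circ$ are non-zero multiples of the two components of $x_0$.

After multiplication by $\chi_H$, this is a function of $(M,z)$ that transforms under $H_0(F_v)$ by $\chi$. Its support is given by two conditions: $x^\circ\in M$ and $y^\circ\in M^*$ are primitive, and the first edge from $M$ to $z$ points to neither end of the apartment. The support is a finite union of $H_0(F_v)$-orbits. On each orbit the path from $M$ to $z$ moves away from the apartment. By \eqref{mass}, the pull-back of $\mu_\phi$ to such an orbit is a constant multiple of a translate of its pull-back to the orbit of $(M_0,z_0)$.

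Outside $p$, the support is also a finite union of $H_0$-orbits modulo an open compact subgroup. Unfolding therefore expresses $\Theta(\beta,\sg,m)$ as a finite linear combination of values $\cL_\lambda(\phi',\chi)$, with $\phi'$ translates of $\phi$.
\end{proof}

\begin{proposition}\label{oc}
The expansion $\Theta$ is that of an overconvergent form.
\end{proposition}
\begin{proof}
Let $Y_0$ be a polydisc of weights $\kappa$ around $1$, small enough to carry a slope decomposition of $\cA$ for $\prod_v(U_v')^2U_v''$ whose finite part supports $\mu_\phi$. Extend $\mu_\phi$ to a functional on this finite projective summand. Let $Y_1$ be a closed polydisc of characters of $\Gamma$ containing $1$ and $\chi$, and put $Y=Y_0\times Y_1$. Twist the functional by the universal character and apply it to $\vartheta$. This gives an expansion $\Theta_Y$ over $\mathcal O(Y)$ that specializes to $\Theta$. By Lemma \ref{Up}, $P(U)\Theta_Y=0$ for some $P\in1+X\mathcal O(Y)[X]$.

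The points of $Y$ at which the twisted weights are $\kappa_v=z^{i_v}$ and $\kappa'_v=z^{j_v}$, with integers $i_v,j_v\ge0$, are Zariski dense. At such a point, $\Psi_\kappa$ is the product of the polynomials $x_{11}^{i}y_{22}^{j}$ and the Schwartz function $\Psi_1$. These polynomials are pluriharmonic highest weight vectors \cite{KV}.

The function $\Psi_1$ is fixed by the Iwahori subgroup of $G$. This is clear for the part in the Siegel parabolic. For the opposite unipotent part, consider the support of the Fourier transform of $\Psi_1$. Only two entries there can have denominator $p$, and they lie in different rows, so the Gram matrix lies in $p^{-1}M_2(\Zp)$.

Hence, for each $h$, the coefficients $\vartheta(\cdot)(h)$ are those of a holomorphic theta series of fixed level and of weight $(i+1,1,-1,-1-j)$ at $v$. Such forms lie in a finite-dimensional space. So $\Theta_Y$ specializes to a holomorphic form at these points.

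It remains to show that the set of $y$ for which the system
\[P(\widetilde U)c=0,\qquad\partial c=0,\qquad A(c)=\Theta_Y\]
has a solution $c\in C^0_y$ is Zariski closed. Write $P(\widetilde U)=I-\alpha\alpha'$, with $I$ invertible and maps $\alpha':C^0\to\mathcal O(Y)^r$ and $\alpha:\mathcal O(Y)^r\to C^0$. The first equation says that $c=I^{-1}\alpha e$ for a unique $e$ with $e=\alpha'I^{-1}\alpha e$. The system thus becomes a linear system over $\mathcal O(Y)$ in the $r$ coordinates of $e$. By (O1) it has at most one solution at each $y$. Locally on $Y$ some $r\times r$ minor is therefore invertible, and solvability is a closed condition.
\end{proof}

\section{Selmer classes from zeros of $p$-adic $L$-functions}\label{sec:gal}

We keep the notation of \S\ref{sec:theta} and put $V=V_g|_{G_K}\otimes\chi$, which is absolutely irreducible.

\begin{theorem}\label{zero}
Assume \textup{(\textbf{Leo})}. If $\cL_\lambda(\cdot,\chi)=0$ on $\pi$, then there is a non-zero class in $H^1(K,V)$ that is unramified outside $p$ and lies in $H^1_{\lambda_v}$ at every prime above $p$.
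\end{theorem}

The proof occupies the rest of this section.

\subsection{A point of the eigenvariety}
By Propositions \ref{coef} and \ref{oc}, the map $(\Psi^p,\phi)\mapsto\Theta$ is non-zero and takes values in cusp forms. It is $G(\widehat F^p)$-equivariant and $H(\widehat F^p)$-invariant, where $H$ acts on $\phi$ through $\pi\otimes\chi_H$. This representation of $H$ is a sum of irreducible representations. Fix one, $\sigma=\otimes\sigma_u$, on which the map is non-zero.

Let $S$ be a large finite set of primes not above $p$. By Howe duality \cite{GT,Mi}, the image of the vectors unramified outside $S$ has the quotient $\otimes_{u\in S}\Pi_u$, where $\Pi_u$ is the irreducible theta lift of $\sigma_u$. Let $\varphi_u$ be the parameter of $\pi_u$ over $K$. At split and at unramified primes, the lift has parameter
\begin{equation}\label{param}
(\varphi_u\otimes\chi)\oplus|\cdot|^{-1/2}\oplus|\cdot|^{1/2}.
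\end{equation}
The twist is $\chi$, not $\chi^{-1}$, because $\Theta$ and $\sigma$ have the same central character. We now choose an idempotent $e_u$ with $e_u\Pi_u\ne0$ for each $u\in S$.

Let $u$ be split. By \cite[Proposition 6.5.3]{BC}, $\Pi_u$ contains a representation of $\GL_4(\mathcal O_{F,u})$ with the following property. Every irreducible representation containing it has the same inertial type as $\Pi_u$, and monodromy in the closure of the orbit of that of $\Pi_u$. Let $e_u$ be its idempotent.

Let $u$ be non-split, so that $\chi_u=1$. Then $\pi_u$ has a $K_u^\times$-invariant functional. As $B_u^\times$ permutes the constituents of $\pi_u|_H$ transitively, $\sigma_u$ has a functional invariant under the stabilizer of an anisotropic vector. Thus $\sigma_u$ has a non-zero theta lift $\sigma'_u$ to $\mathrm U(1,1)$. Since $\sigma_u$ is tempered, $\Pi_u$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\sigma'_u$ \cite[Theorem 4.3]{AG}. Its Jacquet module for the Levi subgroup $K_u^\times\times\mathrm U(1,1)$ therefore contains the exponent $|\cdot|^{-1/2}$.

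Let $e_u$ be the idempotent of a sufficiently deep open subgroup that contains $\mathcal O_{K,u}^\times$ and has an Iwahori factorization for this parabolic. Let $U_u$ be the Hecke operator of a uniformizer of $K_u$. By Casselman's theory, its non-zero eigenvalues correspond to unramified exponents $\psi_u$. We put $\delta_u=\psi_u|\cdot|^{1/2}$.

Apply (O3) to the summand cut out by the $e_u$, with the unramified Hecke operators, the $U_t$ and the $U_u$. We obtain a point $x$ with eigenvalues given by \eqref{eta}, \eqref{param} and $\delta_u=1$. Let $Z$ be an irreducible component through $x$, with its reduced structure.

\subsection{Local properties of the Galois representations}
Let $\Pi$ be the cuspidal representation at a classical point of very regular weight. Its infinitesimal character has no consecutive entries, so its parameter is a sum of conjugate self-dual cuspidal parameters \cite{Mok}. By \cite{Ca1,Ca2}, $\Pi$ is tempered and has a semisimple Galois representation $r$ of $G_K$, pure of weight $-1$, with $r^\tau\simeq r^\vee(1)$. Its Weil--Deligne representations are the parameters of $\Pi$ twisted by $|\cdot|^{1/2}$.

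If the weight at $v$ is $k$, the infinitesimal character is $\ell=k-(\frac12,\frac32,-\frac32,-\frac12)$, and the Hodge--Tate weights at $w$ are $\ell_i+\frac12$. An Iwahori eigenvector with character $\eta$ corresponds to an embedding into the normalized induction of $\eta z^{-k}|z|^{-\rho}$, where $\rho=(\frac32,\frac12,-\frac12,-\frac32)$. Pairing this ordering of the Frobenius eigenvalues with the weights in decreasing order gives the characters
\[(\delta_1,\delta_2,\delta_3,\delta_4)=\big(\eta_1|z|^{-1},\ \eta_2z^{-1},\ \eta_3z^2|z|,\ \eta_4z|z|^2\big)\]
at $w$, and the characters $\ve\delta_{5-i}^{-1}$ at $\bar w$. They vary analytically on $Z$.

The traces of the representations $r$ interpolate to a pseudocharacter on $Z$ \cite{Ch}. So we have a semisimple $r_y$ for each $y\in Z$, unramified outside $S$ and $p$. At $x$, and at each prime of $K$ above $p$,
\[r_x=V\oplus1\oplus\ve,\qquad(\delta_1,\delta_2,\delta_3,\delta_4)=(\delta^+,1,\ve,\delta^-).\]
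Consider the following conditions on a four-dimensional representation $r$ at a point of $Z$.
\begin{itemize}
\item[(L1)] At each prime above $p$, there are non-zero maps $D(r)\to\cR(\delta_4)$ and $\cR(\delta_1\delta_2)\to\wedge^2D(r)$.
\item[(L2)] At each prime above a split $u\in S$, the inertia invariants satisfy $\dim r^I\ge\dim V^I+2$.
\item[(L3)] At each non-split $u\in S$, the unramified character $\delta_u$ is a subrepresentation of $r$.
\end{itemize}
They hold at a Zariski dense set of classical points. Condition (L1) comes from the triangulation; it holds even for a critical refinement, since $\delta_1\delta_2$ has the largest possible weight and $\delta_4$ the smallest. Condition (L2) follows from the choice of $e_u$. For (L3), an exponent $\psi_u$ of a tempered representation is the largest exponent of an indecomposable summand of its parameter \cite{Moe}. It therefore occurs in the kernel of the monodromy.

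\begin{lemma}\label{lattice}
There is a representation $\bar r$ with semisimplification $r_x$ that satisfies \textup{(L1)--(L3)} and has as a quotient a non-split extension $\cE$ of $1$ by $V$ or by $\ve$.
\end{lemma}
\begin{proof}
By left exactness, each condition passes from a representation to its semisimplification. Each is Zariski closed in a family of representations; for (L1) this follows from the finiteness theorem of \cite{KPX}. On a reduced affinoid, a pseudocharacter becomes the trace of a generically semisimple family after a proper surjective base change \cite[Lemma 7.8.11]{BC}. Apply this locally on $Z$ to the closure of the set of $y$ at which $r_y$ satisfies the conditions. We find that this set is closed, so it is all of $Z$.

Let $Z'$ be the space of pairs $(y,\psi)$ such that $\psi$ is a one-dimensional constituent of $r_y$. It is finite over $Z$. At a classical point, $\psi$ is an algebraic Hecke character of weight $-1$, so its Sen weights at $w$ and $\bar w$ add up to $1$. The same then holds on every component of $Z'$ that dominates $Z$. The point $(x,1)$ lies on no such component.

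We may therefore choose a smooth affinoid curve $C\to Z$, with a point $o$ above $x$, whose germ is not contained in the image of the germ of $Z'$ at $(x,1)$. After passing to a finite cover and shrinking, the pseudocharacter on $C$ is the trace of a direct sum of generically absolutely irreducible families. Let $r_1$ be the summand whose fibre at $o$ contains $1$. By the choice of $C$, it has rank at least two.

By Ribet's lattice argument, we may modify $r_1$ at $o$ so that $1$ is the only irreducible quotient of its fibre. Let $\bar r$ be the fibre at $o$ of the modified sum. It has a quotient $\cE$ as required. All but finitely many fibres on $C$ are semisimple and hence satisfy (L1)--(L3). By closedness, so does $\bar r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
At split $u\in S$, condition (L2) says that inertia invariants are exact on a Jordan--H\"older filtration of $\bar r$. So the class of $\cE$ is unramified there. At non-split $u\in S$, condition (L3) gives a non-zero invariant vector. Neither $V$ nor $\ve$ has one, so $\cE$ splits at $u$.

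Suppose that $\cE$ is an extension of $1$ by $\ve$. Then $\wedge^2\bar r$ has graded pieces $\ve\chi^2$, $V\otimes\cE$ and $\ve$. At a prime above $p$, (L1) and \eqref{nomaps} give a non-zero map $\cR(\delta^+)\to D(V)\otimes D(\cE)$. By \eqref{nomaps} again, it lands in $\cR(\delta^+)\otimes D(\cE)$. Hence $\cE$ has a local invariant vector and splits at every prime above $p$. By Kummer theory, its class lies in $\mathcal O_K^\times\otimes L=\mathcal O_F^\times\otimes L$ and is locally trivial at $p$. It is zero by (\textbf{Leo}), a contradiction.

So $\cE$ is an extension of $1$ by $V$. By \eqref{nomaps}, the non-zero map $D(\bar r)\to\cR(\delta^-)$ factors through $D(\cE)$, is non-zero on $D(V)$, and kills $\cR(\delta^+)$. It therefore splits the push-out of $D(\cE)$ along $D(V)\to\cR(\delta^-)$. This says that the class of $\cE$ lies in $H^1_{\lambda_v}$.
\end{proof}

\section{Indivisibility of toric periods}\label{sec:prim}

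\begin{theorem}\label{prim}
Assume \textup{(\textbf{Leo})}. If $g$ is a lift of level $Q$ and $\Sel_Q(\oT)=0$, then $\theta_K(g)\in\Zp^\times$.
\end{theorem}
\begin{proof}
Form the Selmer complex of $T_g\otimes\Lambda_0$ with the following local conditions. Use the ordinary line at ordinary $v$, and the kernel of $c_0$ at supersingular $v\ne v_0$. Use $H^1(K_q,T_g)[-1]\otimes\Lambda_0$ at $q\in Q$, and the unramified condition at the other primes outside $p$. These reduce to the conditions defining $\Sel_Q(\oT)$. At a character of $\Gamma_0$, they are satisfied by the classes of Theorem \ref{zero}. Write $\theta=(\theta_m(g))_m$.

Suppose first that $v_0$ is ordinary, with unit root $\lambda$. The complex is acyclic by Nakayama's lemma. By Lemma \ref{test} and Theorem \ref{zero}, $\theta_\lambda\in\Lambda_0$ has no zero. It is prime to $p$ by Proposition \ref{mu}, hence a unit. Now use \eqref{bottom}.

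Suppose now that $v_0$ is supersingular, with roots $\lambda,\lambda'$, and impose no condition at the primes $w,\bar w$ above $v_0$. Let $W$ and $W^*$ be the local cohomology groups at $w$ and $\bar w$. They are dual free $\Lambda_0$-modules of rank two under $\langle s,s'\rangle=\mathrm{inv}_w(s\cup s'^\tau)$. Since $\Sel_Q(\oT)=0$, the complex is a free module $\mathcal H$ of rank two placed in degree one. It embeds in $W\oplus W^*$, and its reduction is a complement to $H^1_f\oplus H^1_f$.

Apply global reciprocity to $s\cup s^\tau$ for $s\in\mathcal H$. The terms away from $v_0$ vanish, and the two terms above $v_0$ are equal because the cup product is symmetric. Hence $\langle s_w,s_{\bar w}\rangle=0$. Choose a basis $e_1,e_2$ of $W$ such that $e_1$ reduces into $H^1_f$, and let $e_1^*,e_2^*$ be the dual basis. Then $\mathcal H$ has a basis of the form
\[z=e_2+s_1e_1+s_2e_2^*,\qquad z'=e_1^*+s_3e_1+s_4e_2^*.\]
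Isotropy gives $s_2=s_3=0$ and $s_1+s_4=0$. Thus $z\in W$, $z'\in W^*$ and $\langle z,z'\rangle=0$. By Proposition \ref{col} ii), the sequence $c=c(z)$ is primitive.

Let $\theta_\lambda(\chi)=0$. Theorem \ref{zero} gives a non-zero combination of $z(\chi)$ and $z'(\chi)$ that lies in $H^1_\lambda\oplus H^1_\lambda$. The two lines $H^1_\lambda$ annihilate each other, and so do $z(\chi)$ and $z'(\chi)$. Hence $z(\chi)\in H^1_\lambda$. By Proposition \ref{col} iii),
\begin{equation}\label{zeros}
\text{every zero of $\theta_\lambda$ is a zero of $c_\lambda$, and likewise for $\lambda'$.}
\end{equation}

One of $\theta_\lambda$ and $\theta_{\lambda'}$ has infinitely many zeros. Otherwise both would be bounded, and then
\[\theta_m\equiv(\lambda^{m+2}\theta_\lambda-\lambda'^{\,m+2}\theta_{\lambda'})/(\lambda-\lambda')\bmod\omega_m\]
would be divisible by $p$ for large $m$, contrary to Proposition \ref{mu}. Say $\theta_\lambda$ has infinitely many zeros.

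Complete $c$ to a basis $c,c'$ and write $\theta=bc+b'c'$ with $b,b'\in\Lambda_0$. At a zero $\chi$ of $\theta_\lambda$ we have $c_\lambda(\chi)=0$. By Lemma \ref{seq}, $\chi$ has infinite order and $c'_\lambda(\chi)\ne0$. So $b'(\chi)=0$ for infinitely many $\chi$, and $b'=0$.

By \eqref{zeros}, a zero of $b$ would be a common zero of $c_\lambda$ and $c_{\lambda'}$. Lemma \ref{seq} excludes this. As $b$ is prime to $p$ by Proposition \ref{mu}, it is a unit. Hence $\theta$ is primitive, and \eqref{bottom} completes the proof.
\end{proof}

\section{Heegner point bipartite Euler systems}\label{sec:ES}

In this section, Hecke modules are localized at the non-Eisenstein maximal ideal of $\oT$. In particular, divisors on $X_Q$ define points of $J_Q$. Let $h$ be a form of indefinite level $Q$. The Kummer images of the points $x_\mm(t)$ give classes $\kappa_\mm(h)\in H^1(K,T_n\otimes\Lambda_\mm)$. They satisfy \eqref{rec} and \eqref{bottom}. Let $z^\bullet(h)$ be their signed element. In the indefinite case put $z^\bullet=z^\bullet(f)$, so that $z^\bullet(1)$ is a unit times the Kummer class of $y_K$.

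\subsection{Reciprocity laws}
The following laws are due to Bertolini--Darmon \cite{BD}; see \cite{Lo,VO,Ta} for totally real fields. Since the hypotheses vary in these sources, we recall the argument. It uses neither ordinarity nor multiplicity one.

\begin{theorem}\label{recip}
Let $h$ be a form of level $Q$ modulo $p^n$, and let $q\notin Q$ be $n$-admissible. There are a form $h'$ of level $Q\cup\{q\}$ and a choice of CM points at that level such that, up to units of $\Lambda/p^n$,
\[\partial_qz^\bullet(h')=\cL^\bullet(h)\quad\text{if $Q$ is definite},\qquad v_qz^\bullet(h)=\cL^\bullet(h')\quad\text{if $Q$ is indefinite}.\]
\end{theorem}
\begin{proof}
For the geometry used here, see \cite[\S1]{Ne}. Let $Q$ be definite and $J=J_{Q\cup\{q\}}$. Since $\oT$ is absolutely irreducible, $T_pJ=\rho\otimes M$, where $\rho$ is the rank two representation over the Hecke algebra and $M$ is a Hecke module. By \v Cerednik--Drinfeld uniformization, $J$ has toric reduction at $q$. The toric part of $T_pJ$ is the $\Nm q^2$-eigenspace of Frobenius over $K_q$, so the cocharacter group is isomorphic to $M$.

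The dual graph is bipartite, with two copies of $X_Q$ as its vertices. Its Laplacian identifies the component group, a quotient of $M$, with $\Zp[X_Q]/(T_q^2-(\Nm q+1)^2)$. Thus $h$ gives a surjection $M\to\ZZ/p^n$, and hence a form $h':T_pJ\to T_n$. The Kummer class of a local point lies in the cohomology of the toric part, and its image under $h'$ is the value of $h$ on the component of the point. CM points specialize to the corresponding vertices. Therefore $\partial_q\kappa_\mm(h')=\theta_\mm(h)$ for all $\mm$.

Let $Q$ be indefinite, and let $k$ be the residue field of $K_q$. The supersingular locus of $X_Q$ at $q$ is $X_{Q\cup\{q\}}$, and CM points reduce to the corresponding points of this set. Ihara's lemma says that the sum of the two degeneracy maps at $q$ is injective on localized $H^1$ modulo $p$. It holds under (\textbf{Im}) by Manning--Shotton \cite{MS}. By Ribet's argument (see \cite[\S4]{LT}), it implies that $\Zp[X_{Q\cup\{q\}}]\to J_Q(k)\otimes\Zp$ is surjective. Composing with the surjection onto $H^1_{\rm ur}(K_q,T_n)\simeq\ZZ/p^n$ defines $h'$, and $v_q\kappa_\mm(h)=\theta_\mm(h')$.

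In both cases the result follows on passing to signed elements.
\end{proof}

\subsection{Local properties}
\begin{lemma}\label{loc}
We have $z^\bullet(h)\in\Sel_Q(T_n\otimes\Lambda)$.
\end{lemma}
\begin{proof}
At $q\in Q$, the classes $\kappa_\mm(h)$ lie in $H^1_{\rm ord}$ by toric reduction. At additive primes, $H^1(I,T_n)=0$. At the remaining primes outside $p$, the inertia coinvariants of $T_pJ_Q=\rho\otimes M$ are torsion-free, by (\textbf{ram}). Local Kummer classes are torsion, so they are unramified. These conditions survive division by $\widetilde\omega_m$, because multiplication by $\widetilde\omega_m$ is a split injection of $\ZZ/p^n$-modules.

At $v\mid p$, the map $h$ extends to finite flat group schemes over $\Zp$ by Raynaud's theorem. So $\kappa_\mm(h)$ is locally a flat class, that is, the Kummer class of a local point of $E$. If $v$ is ordinary, (\textbf{na}) gives the required condition.

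If $v$ is supersingular, Proposition \ref{col} i) gives $c_m(\kappa_\mm(h))=0$, where $m=m_v$. Put $b=c(z^\bullet(h))^\bullet\in\Lambda/p^n$. Letting the other indices tend to infinity, we get $\widetilde\omega_m^2b\equiv0\bmod\omega_m$, or equivalently $\widetilde\omega_mb\equiv0\bmod\omega_m'$. Modulo $p$, the elements $\widetilde\omega_m$ and $\omega'_m$ are powers of $\gamma-1$, and the difference of their degrees tends to infinity. So $p\mid b$. Since $\Lambda/\omega'_m$ is flat over $\Zp$, induction gives $b=0$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{A formula at each character}
Fix $\chi$. Put $R=\mathcal O/p^n$, let $N$ be its length, and write $\Sel_Q$ for $\Sel_Q(T_n\otimes\chi)$. Valuations are normalized by $\ord\varpi=1$.

Let $q\notin Q$ be $n$-admissible. By Poitou--Tate duality and the action of $\tau$, the Selmer group relaxed at $q$ has self-dual image in the hyperbolic plane $H^1_{\rm ur}\oplus H^1_{\rm ord}$. Such a submodule has the form $\varpi^{N-i}H^1_{\rm ur}\oplus\varpi^iH^1_{\rm ord}$; see \cite[\S2.2]{Ho}. Hence, with $i=\len v_q(\Sel_Q)$,
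\begin{equation}\label{PT}
\partial_q(\Sel_{Q\cup\{q\}})=\varpi^iR,\qquad\len\Sel_{Q\cup\{q\}}=\len\Sel_Q+N-2i.
\end{equation}
The same argument applies to $\oT$. The residual dimension drops by one if $v_q$ is non-zero on $\Sel_Q(\oT)$, and rises by one otherwise.

\begin{proposition}\label{formula}
Let $h$ be a form of definite level $Q$ modulo $p^n$.
\begin{itemize}
\item[i)] If $\Sel_Q$ contains a copy of $R$, then $\cL^\bullet(h)(\chi)=0$.
\item[ii)] If $2\len\Sel_Q<N$, then $2\ord\cL^\bullet(h)(\chi)\ge\len\Sel_Q$. Equality holds under \textup{(\textbf{Leo})}.
\end{itemize}
\end{proposition}
\begin{proof}
For i), use Lemma \ref{cheb} and \eqref{cart} to choose $q$ with $v_q$ injective on the copy of $R$. Then $i=N$ in \eqref{PT}, and Theorem \ref{recip} and Lemma \ref{loc} give the claim.

For ii), put $c=\len\Sel_Q$. Choose $q_1$ with $v_{q_1}$ non-zero on $\Sel_Q(\oT)$; if that group is zero, any $q_1$ will do. Put $\mathcal S=\Sel_{Q\cup\{q_1\}}$. By \eqref{PT} there is $x\in\mathcal S$ such that $\partial_{q_1}x=\varpi^i$ generates $\partial_{q_1}\mathcal S$, with $i\le c$. Choose $q_2$ with $v_{q_2}$ injective on $Rx$. Then $v_{q_2}\mathcal S=\varpi^jR$ with $j\le i$. For $Q'=Q\cup\{q_1,q_2\}$, \eqref{PT} gives
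\[\len\Sel_{Q'}=c-2(i-j)\le c.\]
The residual dimension drops by two, or remains zero.

Applying Theorem \ref{recip} twice gives a form $h'$ of level $Q'$ and a class $z\in\mathcal S$ with $\partial_{q_1}z=\cL^\bullet(h)(\chi)$ and $v_{q_2}z=\cL^\bullet(h')(\chi)$, up to units. Write $z=bx+y$ with $\partial_{q_1}y=0$. The kernel of $\partial_{q_1}$ on $\mathcal S$ lies in $\Sel_Q$, so $v_{q_2}$ maps it into $\varpi^{N-c}R$. As $j<N-c$, we get $\ord v_{q_2}x=j$. Up to units,
\[\cL^\bullet(h)(\chi)=b\varpi^i,\qquad\cL^\bullet(h')(\chi)\equiv b\varpi^j\bmod\varpi^{N-c}.\]
So the inequality for $h'$ implies the inequality for $h$, and likewise for the equality. We are reduced to the case $\Sel_Q(\oT)=0$, where the inequality is trivial.

For the equality, we continue to add pairs of primes until a lift exists, by the method of Ramakrishna \cite{Ra}. Consider deformations of $\oT$ over $F$ with determinant $\ve$ that are flat at $p$, Steinberg at $Q$, unipotently ramified at the multiplicative primes, and unramified outside $p\fn Q$. Let $Y_Q\subset H^1(F,\Ad)$ be their tangent space. By (\textbf{ram}), the local condition at every $u\mid\fn$ is $H^1_{\rm ur}$. By Wiles' formula, $Y_Q$ has the same dimension as its dual Selmer group.

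At a new prime $q$, the Steinberg condition is a complement to the line $H^1_{\rm ur}(F_q,\Ad)$. If some dual Selmer class is non-zero at $q$, global reciprocity shows that $Y_{Q\cup\{q\}}$ is the kernel of restriction to $q$ on $Y_Q$. By Lemma \ref{cheb}, as long as $Y_Q\neq0$ we can thus lower its dimension by one or leave it unchanged, as we please. This is compatible with the conditions on $q_1$ and $q_2$. After an even number of primes we reach $\Sel_Q(\oT)=0$ and $Y_Q=0$.

The deformation ring is now a quotient of $\Zp$, and it surjects onto the localized Hecke algebra of $\Zp[X_Q]$. That algebra is non-zero and flat, so it is $\Zp$. The corresponding representation is new at $\fn^+$, because $\oT$ has conductor $\fn$. So the localized module has rank one, and $h$ is the reduction of a lift. By Theorem \ref{prim} and \eqref{triv}, $\cL^\bullet(h)$ is a unit, as required.
\end{proof}

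\subsection{From characters to ideals}
\begin{lemma}\label{div}
Let $b,b'\in\Lambda$ be non-zero. If $|b(\chi)|\le|b'(\chi)|$ for all $\chi$ outside a hypersurface, then $b'$ divides $b$.
\end{lemma}
\begin{proof}
We may assume that $b$ and $b'$ are coprime. By continuity, the inequality holds for all $\chi$. Then $b$ vanishes wherever $b'$ does. By the Nullstellensatz for $\Lambda[1/p]$, the element $b'$ is a unit times some $p^\mu$. The bound $\sup_\chi|b(\chi)|\le p^{-\mu}$ gives $p^\mu\mid b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the definite case. We have $\cL^\bullet\ne0$ by Proposition \ref{mu}. If $\det\mathsf M$ vanishes at $\chi$, then so does $\cL^\bullet$, by Proposition \ref{formula} i) for all $n$. So $X_\bullet$ is torsion, with characteristic ideal $(\det\mathsf M)$.

If $\det\mathsf M(\chi)\neq0$, then $\len\Sel_\emptyset=\ord\det\mathsf M(\chi)$ for large $n$. By Proposition \ref{formula} ii) and Lemma \ref{div}, $\det\mathsf M$ divides $(\cL^\bullet)^2$, and the two agree up to a unit under (\textbf{Leo}). The ideal $(\det\mathsf M)$ is stable under $\iota$, by the action of $\tau$. So the same statements hold for $\cL^\bullet(\cL^\bullet)^\iota$.

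Consider the indefinite case. Theorem \ref{recip} and Proposition \ref{mu} show that $z^\bullet\ne0$. Suppose that $\mathsf M(\chi)$ has corank at least two. For every $n$ and every $n$-admissible $q$, the group $\Sel_{\{q\}}$ then contains a copy of $R$. So $v_qz^\bullet(\chi)=0$ by Proposition \ref{formula} i), and $z^\bullet(\chi)=0$ by Lemma \ref{cheb}. Hence $\mathsf M$ has corank one, and so does $\mathsf M(\chi)$ whenever $z^\bullet(\chi)\ne0$.

Let $\mathsf M(\chi)$ have corank one. Let $x_\chi$ generate its kernel, and let $l$ be the length of the torsion of its cokernel. For large $n$, choose $q$ such that $v_qx_\chi$ is a unit. Then $\len\Sel_{\{q\}}=l$ by \eqref{PT}. Theorem \ref{recip} and Proposition \ref{formula} ii) give
\begin{equation}\label{index}
2\len\big(\mathcal Ox_\chi/\mathcal Oz^\bullet(\chi)\big)\ge l,\quad\text{with equality under (\textbf{Leo}).}
\end{equation}

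The kernels of $\mathsf M$ and ${}^t\mathsf M$ are reflexive of rank one, hence free. Let $\mathbf a$ and $\mathbf b$ be generators. By self-duality of the Selmer complex, their entries generate the same ideal $\mathfrak a$. The adjugate of $\mathsf M$ is $c\,\mathbf a\,{}^t\mathbf b$, where $c$ generates $\chr(X_{\bullet,\mathrm{tors}})$. Write $z^\bullet=\zeta\mathbf a$. At a character with $z^\bullet(\chi)\ne0$, the two sides of \eqref{index} are
\[2\ord\zeta(\chi)+2\ord\mathfrak a(\chi)\qquad\text{and}\qquad\ord c(\chi)+2\ord\mathfrak a(\chi).\]
By Lemma \ref{div}, $c$ divides $\zeta^2$, and the two agree up to a unit under (\textbf{Leo}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (\textbf{ram}), the Tamagawa numbers of $E/K$ are prime to $p$. So the cokernel of $\mathsf M(1)$ is dual to $\Sel_{p^\infty}(E/K)$. By the formulae of Waldspurger and Gross--Zagier--Zhang \cite{CST}, the analytic rank is $r$ exactly when $\theta_K\ne0$, respectively $y_K\neq0$. The definite case follows from Theorem \ref{main} and \eqref{triv}. In the indefinite case, we saw that $y_K\neq0$ forces corank one. Conversely, corank one gives the equality \eqref{index} at $\chi=1$. Then $y_K$ has infinite order, and $l$ is the length of $\mathrm{Sha}(E/K)[p^\infty]$.
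\end{proof}

\end{document}
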